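\documentclass[a4paper,12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\ind}{\operatorname{ind}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cH}{\mathcal H}
\newcommand{\bi}{\mathbf i}
\newcommand{\one}{\mathbf 1}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}

\title[The vanishing problem is universal]{Cohomology of line bundles on the flag variety for type $A$: the vanishing problem is universal}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We realize the top cohomology group of an arbitrary finite simplicial complex in the cohomology of a line bundle on the flag variety for $GL_N$ in characteristic $p>N$. The weight lies in the lowest $p^2$-alcoves, on a facette independent of $p$, and $N$ is polynomial in the size of the complex.

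It follows that the vanishing behavior on one such facette can change at primes exponentially large in a power of $N$. It also follows that deciding whether a cohomology group of a line bundle vanishes is PSPACE-complete.
\end{abstract}
\maketitle

\section{Introduction}

Let $k$ be an algebraically closed field of characteristic $p>0$, and let $H^i(\lambda)$ be the $i$-th cohomology group of the line bundle of weight $\lambda$ on a flag variety over $k$. The vanishing problem asks for the pairs $(i,\lambda)$ with $H^i(\lambda)\ne0$, see \cite[Problem 2.5]{A23} and \cite{H}. We show that this problem contains the cohomology of arbitrary simplicial complexes, and we determine how hard it is.

The clique complex of a graph has the complete subgraphs as its faces. By barycentric subdivision, every finite simplicial complex is homeomorphic to a clique complex.

\begin{thm}\label{main}
Given a graph with $m\ge1$ vertices and clique complex $K$, one can construct in polynomial time integers $N=O(m^4)$ and $e$, and vectors $\xi^0,\xi^1\in\{0,\dots,N-1\}^N$, with the following property. For every prime $p>N$ the weight $\lambda_p=\xi^0+p\xi^1-\rho$ of $GL_N$ lies in the lowest $p^2$-alcoves, $H^i(\lambda_p)=0$ for $i>e+\dim K$, and
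\begin{equation}\label{eq:main}
H^{e+\dim K}(\lambda_p)\simeq \widetilde H^{\dim K}(K;k)\otimes L_p
\end{equation}
for a simple $GL_N$-module $L_p$.
\end{thm}

After rescaling by $1/p$, all the $\lambda_p+\rho$ lie on the same facette. For type $G_2$, Andersen and Kaneda \cite{AK} describe the vanishing behavior in the lowest $p^2$-alcoves by figures which serve for all $p>5$. In large rank no such figure can be valid until $p$ is enormous.

\begin{thm}\label{primes}
For every integer $q\ge2$ there are $N=O((\log q)^4)$, $i$, $\xi^0$ and $\xi^1$ as above such that, for all primes $p>N$,
\[
H^i(\xi^0+p\xi^1-\rho)\ne0\quad\Longleftrightarrow\quad p\text{ divides }q .
\]
\end{thm}

\begin{thm}\label{pspace}
The following problem is PSPACE-complete: given a prime $p$, integers $N,i$ and a weight $\lambda$ of $GL_N$, all in unary, decide whether $H^i(\lambda)=0$. It remains so if $p>N$, the weight lies in the lowest $p^2$-alcoves, and $H^j(\lambda)=0$ for all $j>i$.
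\end{thm}

Bott's theorem in characteristic $0$, Kempf's theorem, and Andersen's criterion for $H^1$ \cite{A79} are rules that can be checked in polynomial time. Unless $\mathrm P=\mathrm{PSPACE}$, no such rule covers all degrees. Unless $\mathrm{NP}=\mathrm{PSPACE}$, neither vanishing nor non-vanishing can be characterized by the existence of a tableau, an alcove walk, or any other witness checkable in polynomial time. Both the rank and the prime vary in Theorem \ref{pspace}, and we make no claim about a single group or a single prime.

The known descriptions beyond $H^1$ concern special families. They include $SL_3$ \cite{G,D}, the other groups of rank two \cite{A81,AK}, the incidence correspondence \cite{GR,KMRR}, and certain stable cohomology groups \cite{RV}. The last of these show that the non-vanishing degrees need not form an interval. Theorem \ref{primes} is an analogue of Williamson's torsion explosion \cite{W}, whose proof we do not use. For arbitrary coherent sheaves on projective space, hardness is proved in \cite{BL}.

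The proof has three steps. Section 3 realizes $\Ext$-groups from a Weyl module as the full cohomology of a line bundle for a larger group. Sections 4 and 5 compute some of these groups by means of the Hecke algebra action of Arakawa and Suzuki \cite{AS}. The answer involves a simplicial complex defined by shuffling words, and Section 6 shows that every clique complex arises in this way.

\section{Notation and preliminaries}

Our reference for standard facts is \cite{J}. Let $B\subset GL_n$ be the lower triangular subgroup and put $\rho=(0,-1,\dots,1-n)$. A weight $\lambda$ lies in the lowest $p^2$-alcoves if the entries of $\lambda+\rho$ differ by less than $p^2$. For $\xi\in\Z^n$ set
\[
\cH(\xi)=R\ind_B^{GL_n}(\xi-\rho),
\]
a complex with cohomology groups $H^i(\xi-\rho)$. It is zero if two adjacent entries of $\xi$ are equal.

We write $S^\downarrow$ and $S^\uparrow$ for the decreasing and increasing lists of a finite set $S\subset\Z$. The Weyl module, dual Weyl module and simple module of highest weight $S^\downarrow-\rho$ are denoted $\Delta(S)$, $\nabla(S)$ and $L(S)$. By Kempf's theorem $\cH(S^\downarrow)=\nabla(S)$. If $\tau$ denotes contravariant duality, Serre duality reads
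\begin{equation}\label{serre}
\cH(\xi_1,\dots,\xi_n)^\tau\simeq\cH(\xi_n,\dots,\xi_1)\bigl[\tbinom n2\bigr].
\end{equation}

We use the strong linkage principle \cite[II.6.13]{J} in the following form. If $L(S)$ is a composition factor of the cohomology of $\cH(\xi)$, then $S\subset[\min\xi,\max\xi]$, and $S$ and $\xi$ have the same multiset of residues modulo $p$.

Recall also that $\Ext^\bullet(\Delta(S),\nabla(S'))$ is $k$ in degree $0$ if $S=S'$, and is zero otherwise. Moreover, $\Ext^\bullet(\Delta(S),L(S'))\ne0$ implies $S^\downarrow\le S'^\downarrow$ in the dominance order, and hence $\min S\ge\min S'$.

\section{Methods}

\begin{prop}\label{peel}
Let $S$ have $n$ elements, put $x=\min S$, and let $\xi\in\Z^n$.
\begin{itemize}
\item[i)] If all entries of $\xi$ exceed $x$, then $\Ext^\bullet(\Delta(S),\cH(\xi))=0$.
\item[ii)] Suppose that $\xi_j=x$ and that all other entries exceed $x$. Let $\xi'$ be $\xi$ with this entry deleted. Then
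\[
\Ext^{i+n-j}_{GL_n}(\Delta(S),\cH(\xi))\simeq\Ext^{i}_{GL_{n-1}}(\Delta(S\setminus\{x\}),\cH(\xi')).
\]
\end{itemize}
\end{prop}

\begin{proof}
Part i) follows from Section 2. For ii), suppose first that $j<n$, and put $y=\xi_{j+1}$. Induce to the $j$-th minimal parabolic subgroup. The weight with entries $x,y$ gives a Weyl module in degree $1$, and the weight with entries $y,x$ gives the dual Weyl module in degree $0$. The cone of the canonical map between these modules is built from dual Weyl modules with entries $y-c>x+c$, where $c\ge1$. By i) these do not contribute. So we may move $x$ one step to the right at the cost of one degree.

Now let $j=n$. The left side is $H^i(B,\Delta(S)^*\otimes(\xi-\rho))$. All weights of the coefficient module have last coordinate $\le0$. The part with last coordinate $0$ is the corresponding module for $GL_{n-1}$. Let $U'\subset B$ be the unipotent subgroup given by the last row. The non-constant weight vectors in $k[U']$ have negative last coordinate. Hence only that part survives in the invariants of the last factor $GL_1$ on the Hochschild complex of $U'$. This proves ii).
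\end{proof}

Fix $1\le w\le p$ and put
\begin{equation}\label{omega}
\Omega=\{x+py\mid 0\le x<w,\ 0\le y<n\},\qquad N=|\Omega|=wn .
\end{equation}
By strong linkage, if all entries of a vector $\zeta$ lie in $\Omega$, then all composition factors of $\cH(\zeta)$ have the form $L(S')$ with $S'\subset\Omega$.

The next result is a variant of the duality between the exceptional collections on a Grassmannian, see \cite{Ka,E}. Compare also the stable cohomology of \cite{RV}.

\begin{prop}\label{fill}
Let $\xi\in\Omega^n$, and let $S\subset\Omega$ have $n$ elements. Put $\kappa=(\Omega\setminus S)^\uparrow$, and let $e_0$ be the number of pairs of entries of $(S^\downarrow,\kappa)$ that occur in increasing order. Then for all $i$
\[
H^{i+e_0}\bigl((\xi,\kappa)-\rho\bigr)\simeq\Ext^i_{GL_n}(\Delta(S),\cH(\xi))\otimes L(\Omega).
\]
\end{prop}

\begin{proof}
The only possible composition factor on the left is $L(\Omega)$, and $L(\Omega)=\Delta(\Omega)=\nabla(\Omega)$. The left side is therefore $\Ext^{i+e_0}(\Delta(\Omega),\cH(\xi,\kappa))\otimes L(\Omega)$.

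Induce in stages through the parabolic subgroup with Levi factor $GL_n\times GL_{N-n}$. This gives a triangulated functor $\Phi$ on complexes of $GL_n$-modules such that
\[
\Phi(\cH(\zeta))=R\Hom(\Delta(\Omega),\cH(\zeta,\kappa))\qquad(\zeta\in\Z^n).
\]
We claim that, for $S'\subset\Omega$, the complex $\Phi(\nabla(S'))$ is $k[-e_0]$ if $S'=S$ and is zero otherwise.

Consider $x=\min\Omega$ and the vector $(S'^\downarrow,\kappa)$. If $x$ does not occur in it, Proposition \ref{peel}.i) gives zero. If $x$ occurs twice, the two occurrences are adjacent and we again get zero. If it occurs once, we delete it by Proposition \ref{peel}.ii). These steps are valid for any finite set $\Omega$, so we may repeat them. We reach the end exactly when $S'=S$, and the total shift is then $e_0$. This proves the claim.

The cone of $\Delta(S)\to\nabla(S)$ is built from modules $\nabla(S')$ with $S'\subset\Omega$ and $S'\ne S$. Hence $\Phi(\Delta(S))\simeq\Phi(\nabla(S))$. A non-zero class in $H^{e_0}\Phi(\Delta(S))$ defines natural maps
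\[
\Ext^i(\Delta(S),M)\longrightarrow H^{i+e_0}\Phi(M).
\]
They are isomorphisms for $M=\nabla(S')$ with $S'\subset\Omega$. So they are isomorphisms on the triangulated category generated by these modules, which contains $\cH(\xi)$.
\end{proof}

\section{A Koszul complex}

\subsection{Programs}
A \emph{program} consists of the following data:
\begin{itemize}
\item integers $0\le a_t<b_t<w$ for $t=1,\dots,r$, where $b_1\ge\dots\ge b_r$;
\item a non-empty word $\bi$ in the letters $0,\dots,w-2$, cut into $s$ consecutive blocks.
\end{itemize}
The block $\alpha$ is either \emph{short}, consisting of one letter $c_\alpha$, or \emph{long}, consisting of the letters $c_\alpha,c_\alpha+1$. Its length is denoted $\ell_\alpha$.

Think of $r$ beads, of which the $t$-th starts at the site $a_t$ and has target $b_t$. A site may hold several beads. To execute the letter $x$ is to move one bead from $x$ to $x+1$. A word is \emph{admissible} if it can be executed so that every bead ends on its target.

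We require that $\bi$ be admissible, so its length is $d=\sum\ell_\alpha=\sum(b_t-a_t)$. For a set $I$ of long blocks, let $\bi(I)$ be the word obtained by reversing the blocks in $I$. Put
\[
\mathcal K=\{I\mid \bi(I)\text{ is admissible}\}.
\]

In this section and the next we fix a program, put $n=r+s$, and assume $p>wn$. Since $d\le r(w-1)$, we have $p>d+w$. Set
\[
\hat a_t=a_t+p(r-t),\qquad \hat b_t=b_t+p(r-t),\qquad \hat c_\alpha=c_\alpha+p(n-\alpha),
\]
and
\begin{equation}\label{xiS}
\begin{split}
\xi&=(\hat a_1,\dots,\hat a_r,\ \hat c_1+\ell_1,\dots,\hat c_s+\ell_s),\\
S&=\{\hat c_1,\dots,\hat c_s,\ \hat b_1,\dots,\hat b_r\}.
\end{split}
\end{equation}
All these entries lie in the set $\Omega$ of \eqref{omega}.

\subsection{Reduction to Lie algebra cohomology}
Let $P\supset B$ be the parabolic subgroup of $G=GL_n$ with Levi factor $L=GL_s\times GL_r$. Let $P^+=LU^+$ be its opposite. Put $V'=k^s$, $V=k^r$ and $Y=V\otimes V'^*$. Then $Y$ is the Lie algebra of the unipotent radical of $P$, and we identify it with the dual of $\mathfrak u^+=\operatorname{Lie}U^+$. Let
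\[
W=\nabla(\eta)\boxtimes\nabla(\nu),\qquad \eta_\alpha=\hat c_\alpha+\ell_\alpha+\alpha-1,\qquad \nu_t=\hat a_t+s+t-1 .
\]
Here the arguments of $\nabla$ are highest weights. Thus $(\eta,\nu)+\rho$ is the decreasing rearrangement of $\xi$.

The \emph{layer} of a weight is the sum of its last $r$ coordinates minus $\sum\nu_t$. So $W$ lies in layer $0$, and the Weyl module $\Delta_L(S)$ for $L$ lies in layer $d$. Let $M=\Sym(Y)\otimes W$ be the generalized Verma module induced from the $P^+$-module $W$.

\begin{prop}\label{lie}
The group $\Ext^{rs+j}_G(\Delta(S),\cH(\xi))$ is the $j$-th cohomology of the complex
\begin{equation}\label{CE}
\Hom_L\bigl(\Delta_L(S),\ \Lambda^\bullet Y\otimes\Sym^{d-\bullet}Y\otimes W\bigr),
\end{equation}
whose differential is that of the cochain complex of $\mathfrak u^+$ with values in $M$.
\end{prop}

\begin{proof}
By \eqref{serre} we have $\cH(\xi)[rs]\simeq(R\ind_P^GW^\tau)^\tau$. For an $L$-module $F$, let $J(F)$ be the space of sections of the associated bundle on the $d$-th infinitesimal neighborhood of the base point of $G/P$. Restriction gives a $P$-equivariant map $R\ind_P^GF\to J(F)$. We claim that for $F=W^\tau$ its cone has cohomology only in layers $>d$.

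It suffices to treat $F=\nabla_L(\gamma)$, where $\gamma$ is $L$-dominant and below $(\eta,\nu)$ in the order for $L$. The $s$-th entry of $\gamma+\rho$ then exceeds the next one by at least $\hat c_s+\ell_s-\hat a_1>d$. By Kempf's theorem $R\ind_P^GF=\nabla(\gamma)$. This module embeds in the space $k[U^+]\otimes F$ of sections over the big cell. Weyl's formula writes its character as an alternating sum of the characters of $k[U^+]\otimes\nabla_L(y\cdot\gamma)$, where $y$ runs over minimal coset representatives. The terms with $y\ne1$ lie in layers $>d$. So the embedding is bijective in layers $\le d$, and the claim follows.

Since $d<p$, the module $J(W^\tau)^\tau$ is the part of $M$ in layers $\le d$. For a complex $X$ of $G$-modules we have
\[
R\Hom_G(\Delta(S),X)=R\Hom_L\bigl(\Delta_L(S),R\Gamma(U^+,X)\bigr).
\]
The right side makes sense for $P^+$-modules. It vanishes on modules in layers $>d$, because $k[U^+]$ lies in layers $\ge0$. We may therefore replace $\cH(\xi)[rs]$ by $M$.

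The de Rham complex of the vector group $U^+$ resolves $k$ in layers $<p$, and its terms are injective for $U^+$. So in layer $d$ the complex $R\Gamma(U^+,M)$ is the cochain complex of $\mathfrak u^+$. Its terms are direct summands of $Y^{\otimes d}\otimes W$. They have good filtrations, so $R\Hom_L$ may be replaced by $\Hom_L$.
\end{proof}

\subsection{Two multiplicity spaces}
We have $\Hom_L(\Delta_L(S),Y^{\otimes d}\otimes W)=E\otimes E'$. Here $E$ is the space of highest weight vectors of weight $(\nu_t+b_t-a_t)_t$ in $V^{\otimes d}\otimes\nabla(\nu)$. Likewise $E'$ is the space of highest weight vectors of weight $(\eta_\alpha-\ell_\alpha)_\alpha$ in $(V'^*)^{\otimes d}\otimes\nabla(\eta)$.

The transpositions of tensor factors act on these spaces, and we denote them by $\sigma_{ij}$ and $\sigma'_{ij}$. So do the Casimir operators
\[
\omega_i(v_t\otimes y)=\sum_u v_u\otimes e_{tu}y,\qquad
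\omega_i'(v_\beta^*\otimes y)=\sum_\alpha v_\alpha^*\otimes e_{\alpha\beta}y .
\]
In these formulas the basis vector stands in the $i$-th tensor factor, and the $e$'s are matrix units. Put
\[
x_i=\omega_i-s+\sum_{j<i}\sigma_{ij}.
\]
As in \cite{AS}, the $x_i$ commute with each other, $\sigma_{i,i+1}$ commutes with $x_j$ for $j\ne i,i+1$, and
\begin{equation}\label{hecke}
\sigma_{i,i+1}x_{i+1}=x_i\sigma_{i,i+1}+1 .
\end{equation}

\begin{prop}\label{bases}
\begin{itemize}
\item[i)] $E$ is the permutation module on the maps $g:\{1,\dots,d\}\to\{1,\dots,r\}$ with fibres of sizes $b_t-a_t$, and
\begin{multline*}
x_ig=\bigl(a_{g(i)}+\#\{j<i\mid g(j)=g(i)\}\bigr)g\\
+\sum_{j<i,\ g(j)<g(i)}\sigma_{ij}g\ -\sum_{j>i,\ g(j)>g(i)}\sigma_{ij}g .
\end{multline*}
\item[ii)] $E'$ is the permutation module on the maps $f:\{1,\dots,d\}\to\{1,\dots,s\}$ with fibres of sizes $\ell_\alpha$, and
\[
\omega'_if=(c_{f(i)}+\ell_{f(i)}+s-1)f+\sum_{f(j)<f(i)}\sigma'_{ij}f .
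\]
\end{itemize}
\end{prop}

\begin{proof}
Let $\pi$ be the projection along the top weight space of $\nabla(\nu)$. By Frobenius reciprocity it embeds $E$ in a weight space of $V^{\otimes d}$, and this weight space has the stated basis. As $\hat b_{t+1}<\hat a_t$, Pieri's rule shows that the dimensions agree.

Let $\phi\in E$. Then $\pi(1\otimes e_{tu})\phi$ is $0$ for $t>u$ and is $\nu_t\pi\phi$ for $t=u$. For $t<u$ it is $-e_{tu}\pi\phi$, because $\phi$ is a highest weight vector. Expanding the action of $e_{tu}$ over the $d$ tensor factors gives
\[
\omega_ig=(\nu_{g(i)}-g(i)+1)g-\sum_{g(j)>g(i)}\sigma_{ij}g .
\]
This proves i). The same calculation for $E'$ gives
\[
\omega_i'f=(\eta_{f(i)}+s-f(i))f+\sum_{f(j)<f(i)}\sigma'_{ij}f,
\]
which is ii).
\end{proof}

\subsection{The differential}
We attach operators on $E$ to the blocks of $\bi$. For a short block in position $i$, put $z_\alpha=x_i-c_\alpha$. For a long block in positions $i,i+1$, put
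\[
\sigma_\alpha=\sigma_{i,i+1},\qquad z_\alpha=x_i+x_{i+1}-2c_\alpha-1,\qquad \psi_\alpha=x_i-x_{i+1}+\sigma_\alpha .
\]
Operators from different blocks commute. By \eqref{hecke},
\begin{equation}\label{psi}
\psi_\alpha\sigma_\alpha=-\sigma_\alpha\psi_\alpha,\qquad \psi_\alpha^2=(x_i-x_{i+1})^2-1 .
\end{equation}
Moreover $z_\alpha$ and $\psi_\alpha^2$ commute with all the operators just defined.

For a set $I$ of long blocks, let $E_I\subset E$ be the subspace where $\sigma_\alpha=-1$ for $\alpha\in I$ and $\sigma_\alpha=1$ for the other long blocks. The maps $\psi_\alpha:E_I\to E_{I\cup\{\alpha\}}$ form a commutative cube. Let $C$ be its total complex, with $E_I$ in degree $|I|$.

\begin{prop}\label{koszul}
The complex \eqref{CE} is isomorphic to the Koszul cochain complex of $z_1,\dots,z_s$ acting on $C$.
\end{prop}

\begin{proof}
Let $\Theta$ be the exterior algebra on $\theta_1,\dots,\theta_d$. For $J\subset\{1,\dots,d\}$, let $\theta_J$ be the corresponding monomial, and use it to mark the tensor factors of $Y^{\otimes d}$ that go into the exterior power. This identifies \eqref{CE} with the coinvariants $(\Theta\otimes E\otimes E')_{\mathfrak S_d}$.

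The differential is $\partial=\sum_{u,\alpha}(e_{u\alpha}\wedge\,\cdot\,)\otimes e_{\alpha u}$. To commute $e_{\alpha u}\in\mathfrak u^+$ past elements of $Y$ we need only
\begin{align*}
[e_{\alpha u},e_{t\beta}]&=\delta_{ut}e_{\alpha\beta}-\delta_{\alpha\beta}e_{tu},\\
[[e_{\alpha u},e_{t\beta}],e_{t'\beta'}]&=-\delta_{ut}\delta_{\alpha\beta'}e_{t'\beta}-\delta_{\alpha\beta}\delta_{ut'}e_{t\beta'} .
\end{align*}
These give
\[
-\partial(\theta_J\otimes y)=\sum_{i\notin J}\theta_i\theta_J\otimes\Bigl(\omega_i-\omega_i'+\sum_{j\notin J\cup\{i\}}\sigma'_{ij}\Bigr)y .
\]

Let $f$ be the weakly increasing basis element of $E'$, so that $f(i)$ is the block containing position $i$. Its stabilizer is the group $\Sigma$ generated by the $\sigma_\alpha$. Tensoring with $f$ identifies $(\Theta\otimes E)_\Sigma$ with our complex. By Proposition \ref{bases}.ii), the transpositions $\sigma'_{ij}$ that remain in the last formula are the following:
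\begin{itemize}
\item those with $j\in J$ and $f(j)<f(i)$, with sign $-$;
\item those with $j\notin J\cup\{i\}$ and $f(j)\ge f(i)$, with sign $+$.
\end{itemize}
In the coinvariants, $\theta_i\theta_J\otimes y\otimes\sigma'_{ij}f$ equals $-\theta_i\theta_J\otimes\sigma_{ij}y\otimes f$ in the first case, and $\theta_j\theta_J\otimes\sigma_{ij}y\otimes f$ in the second. Interchange the names $i,j$ in the second sum. Then $-\partial(\theta_J\otimes y)$ becomes, for $y\in E$,
\[
\sum_{i\notin J}\theta_i\theta_J\otimes\Bigl(\omega_i-s-c_{f(i)}-\ell_{f(i)}+1+\sum_{f(j)<f(i)}\sigma_{ij}+\sum_{\substack{f(j)=f(i)\\ j\notin J\cup\{i\}}}\sigma_{ij}\Bigr)y .
\]
This is a sum of contributions of the individual blocks. Each involves only the $\theta_i$, $x_i$ and $\sigma_\alpha$ of its own block. A short block contributes $\theta_iz_\alpha$.

Consider a long block in positions $i,i+1$, and drop the index $\alpha$. Let $E^\pm$ be the eigenspaces of $\sigma$, and let $\pi^-$ be the projection onto $E^-$. In degrees $0,1,2$ the coinvariants are $E^+$, $\theta_iE$ and $\theta_{i+1}\theta_iE^-$. For $y\in E^+$ the first map is
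\[
y\mapsto\theta_i(x_i-c-1+\sigma)y+\theta_{i+1}(x_{i+1}-c-1)y=2\theta_i(x_i-c)y=\theta_i(z+\psi)y .
\]
Here we used $\theta_{i+1}y'=\theta_i\sigma y'$ and \eqref{hecke}. The second map is
\[
\pi^-(x_{i+1}-\sigma-c-1)=\pi^-(x_{i+1}-c)=\tfrac12\pi^-(z-\psi).
\]
Since $E=E^+\oplus E^-$, this is, up to scalars, the Koszul complex of $z$ acting on $\psi:E^+\to E^-$.
\end{proof}

Koszul complexes of this kind also compute extensions for graded Hecke algebras, see \cite{Ch}.

\section{The top degree}

Let $\one\in E$ be the sum of all basis elements. The following resembles the embedding of standard modules of $p$-adic $GL_d$ in their Whittaker models \cite{JS}.

\begin{prop}\label{cyclic}
$E=k[x_1,\dots,x_d]\one$.
\end{prop}

\begin{proof}
By \eqref{hecke} the right side is stable under $\mathfrak S_d$. So it suffices to show that it contains one basis element. We use induction on $d$.

Let $\one_t$ be the sum of the $g$ with $g(1)=t$. Proposition \ref{bases}.i) gives
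\[
x_1\one_t=a_t\one_t-(b_t-a_t)\sum_{u>t}\one_u .
\]
Solving this triangular system with an indeterminate $T$, we get
\[
(T-x_1)^{-1}\one=\sum_t\frac1{T-a_t}\prod_{u<t}\frac{T-b_u}{T-a_u}\ \one_t .
\]
Multiply by $\prod_{u<r}(T-a_u)$ and take the coefficient of $T^{-1}$ in the expansion at infinity. This yields
\[
\prod_{u<r}(x_1-a_u)\,\one=\prod_{u<r}(a_r-b_u)\,\one_r .
\]
The scalar is non-zero in $k$, because $0\le a_r<b_r\le b_u<p$.

On the span of the $g$ with $g(1)=r$, the operators $x_2,\dots,x_d$ act by the formula of Proposition \ref{bases}.i), with $a_r$ replaced by $a_r+1$. We discard the last bead if $a_r+1=b_r$. The induction hypothesis now applies to $\one_r$.
\end{proof}

\begin{prop}\label{top}
The set $\mathcal K$ is a simplicial complex. Put $D=\dim\mathcal K+1$. Then $\Ext^j_G(\Delta(S),\cH(\xi))=0$ for $j>rs+s+D$, and
\[
\Ext^{rs+s+D}_G(\Delta(S),\cH(\xi))\simeq\widetilde H^{D-1}(\mathcal K;k).
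\]
\end{prop}

\begin{proof}
Let $Z$ be the polynomial ring on the operators $z_\alpha$ and $\psi_\alpha^2$, and let $\mathfrak m$ be the ideal they generate. Each $\psi_\alpha^2$ is null-homotopic on $C$, with homotopy $\psi_\alpha$. Each $z_\alpha$ is null-homotopic on the Koszul complex. So we may replace $E$ by its summand on which $\mathfrak m$ is nilpotent, and $\one$ by its component there. We keep the notation.

Put $\psi_I=\prod_{\alpha\in I}\psi_\alpha$. Since $\sigma_\alpha\one=\one$, Proposition \ref{cyclic} gives $E=\sum_IZ\psi_I\one$. By \eqref{psi} it follows that
\begin{equation}\label{gen}
E_I=Z\,\psi_I\one .
\end{equation}
In particular, the sets $I$ with $E_I\ne0$ form a simplicial complex. We show that it is $\mathcal K$.

Take a composition series of $E$ for the algebra generated by the $x_i$ and the $\sigma_\alpha$. Each $\psi_\alpha$ generates a nilpotent ideal, so it kills the composition factors. These are therefore one-dimensional, with $z_\alpha=0$ and $x_i-x_{i+1}=-\sigma_\alpha$. A factor contributing to $E_I$ has $(x_1,\dots,x_d)=\bi(I)$. Hence $\dim E_I$ is the multiplicity of $\bi(I)$ as a generalized eigenvalue of the $x_i$.

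The formula in Proposition \ref{bases}.i) is triangular for the lexicographic order. Its diagonal entries are the letters executed when the $i$-th move is made by the bead $g(i)$. All letters lie in $[0,p)$. So $E_I\ne0$ if and only if $\bi(I)$ is admissible.

Thus $C$ vanishes above degree $D$, and the Koszul complex vanishes above degree $s+D$. Its cohomology in degree $s+D$ is $H^D(C)/(z_1,\dots,z_s)H^D(C)$. The $\psi_\alpha^2$ kill $H^D(C)$, and tensor products are right exact. So this group equals
\[
H^D(C)\otimes_ZZ/\mathfrak m=H^D(C\otimes_ZZ/\mathfrak m).
\]
By \eqref{gen} and Nakayama's lemma, $C\otimes_ZZ/\mathfrak m$ has the basis $\psi_I\one$ with $I\in\mathcal K$. It is the augmented cochain complex of $\mathcal K$. Now apply Propositions \ref{lie} and \ref{koszul}.
\end{proof}

\section{Clique complexes}

The complexes $\mathcal K$ are related to the subword complexes of \cite{KM}, which are balls or spheres. The presence of short blocks makes them much more general.

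\begin{prop}\label{program}
Let $K$ be the clique complex of a graph on $\{1,\dots,m\}$. One can construct in polynomial time a program with $\mathcal K=K$, $w=6m+3$, $r=O(m^2)$ and $d=O(m^3)$.
\end{prop}

\subsection{Greedy execution}
We use beads of colors $c=0,\dots,2m$. A bead of color $c$ starts at $-1-c$ and has target $2m+1+c$. At the end all sites are shifted by $2m+1$, so that they lie in $[0,w)$.

An execution is \emph{greedy} if each letter moves a bead of the largest color available at its site. A word which can bring all beads from some configuration to their targets can do so greedily. Indeed, suppose that a bead is moved while one of larger color stays behind. The two must share a site again later, and we may interchange them between these two times. Repeat this from left to right along the word.

For a configuration, let $R(x,c)$ be the number of beads of color $\ge c$ at sites $\ge x$. The greedy execution of the letter $x$ replaces $R(x+1,c)$ by
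\begin{equation}\label{greedy}
\min\{R(x+1,c)+1,\ R(x,c)\}
\end{equation}
and changes no other value of $R$.

The \emph{run} from $x$ to $y$ is the word $x,x+1,\dots,y-1$. To \emph{bring} a bead of color $c$ to $x$ is to append the run from $-1-c$ to $x$. We call $0,2,\dots,2m$ the \emph{depots}.

\subsection{The first half of the word}
Bring four beads of color $0$ to each depot, and one to each of the sites $1,3,\dots,2m-1$. Then do the following for $v=1,\dots,m$ in turn.
\begin{itemize}
\item[a)] Bring four beads of color $2v-1$ to each depot.
\item[b)] Bring one bead of color $2v$ to the depot $2v-2$.
\item[c)] Append the long block $2v-2,\,2v-1$, and label it $v$.
\item[d)] Append the run from $2v$ to $2m$.
\item[e)] Bring four beads of color $2v$ to each depot.
\end{itemize}
The beads of the program are those brought here. All blocks except those in c) are short.

Execute this word greedily, with the blocks in $I$ reversed. Colors are brought in weakly increasing order, so a bead being brought never meets a larger color. The same holds for the bead moved in d).

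If $v\notin I$, steps c) and d) carry the bead of color $2v$ to the last depot. If $v\in I$, that bead stops at $2v-1$. In that case the bead of color $0$ moves from $2v-1$ to $2v$, and a bead of color $2v-1$ moves from $2v$ to the last depot. Hence the resulting functions $R_I$ satisfy
\[
R_I=R_\emptyset-\sum_{v\in I}\chi_v ,
\]
where $\chi_v$ is the characteristic function of the hook
\[
\{(2v,c)\mid 1\le c\le2v\}\ \cup\ \{(x,2v)\mid 2v\le x\le2m\}.
\]
For $u<v$ the hooks $u$ and $v$ meet only at $(2v,2u)$. No point lies on three hooks.

Define a function $\delta(x,c)$ which is zero outside $[1,2m]^2$. Inside this square put $\delta(2v-1,2u)=\delta(2v,2u)=1$ if $u<v$ are not adjacent in the graph, and put $\delta=2$ elsewhere. Let $R^*=R_\emptyset-\delta$. Then
\begin{equation}\label{clique}
R_I\ge R^*\quad\Longleftrightarrow\quad I\in K .
\end{equation}

The function $R^*$ belongs to a configuration. To see this, recall that the number of beads of color $c$ at $x$ is
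\[
R(x,c)-R(x+1,c)-R(x,c+1)+R(x+1,c+1).
\]
Subtracting $\delta$ changes this number only when $x$ is a depot and $0\le c\le2m$, and then by at most $4$. For $I=\emptyset$ every depot holds at least four beads of each color, so the numbers stay non-negative.

Call this configuration $\mathcal T$. Since $\delta(x,0)=\delta(0,c)=0$, it has the same number of beads at each site, and of each color, as the configurations above.

\subsection{The second half of the word}
For $c=2m,\dots,0$ in turn, and for each bead of color $c$ in $\mathcal T$, append the run from its site in $\mathcal T$ to its target. All these letters are short blocks.

\begin{proof}[Proof of Proposition \ref{program}]
The size bounds are clear. By \eqref{clique} we must show that $\bi(I)$ is admissible if and only if $R_I\ge R^*$.

The second half brings $\mathcal T$ to the targets, so it does so greedily. The rule \eqref{greedy} is monotone. If $R_I\ge R^*$, the greedy execution starting from $R_I$ therefore ends with a function at least as large as that of the target configuration. It also ends with the same number of beads at each site. The target configuration is sorted by color, so it has the largest possible function. Hence the two agree, and $\bi(I)$ is admissible.

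Conversely, let $\bi(I)$ be admissible, and execute it greedily. Fix $1\le x,c\le2m$. Every bead of color $\ge c$ must use the letter $2m+c$. This letter occurs only in the runs of the second half for the colors $\ge c$, and these runs come first in that half. If such a bead lies to the left of $x$ after the first half, it must also use the letter $x-1$ within these runs. There the letter $x-1$ occurs once for each bead of $\mathcal T$ of color $\ge c$ to the left of $x$. Hence $R_I(x,c)\ge R^*(x,c)$. Outside the square the two functions agree.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Take the program of Proposition \ref{program}. Define $\xi$ and $S$ by \eqref{xiS}, and $\Omega$ and $N=w(r+s)=O(m^4)$ by \eqref{omega}. With $\kappa$ and $e_0$ as in Proposition \ref{fill}, put
\[
\lambda_p=(\xi,\kappa)-\rho,\qquad e=e_0+rs+s+1 .
\]
The elements $x+py$ of $\Omega$ are ordered lexicographically by $(y,x)$. So $e$ does not depend on $p$, and $(\xi,\kappa)=\xi^0+p\xi^1$ with $\xi^0,\xi^1$ independent of $p$. All entries of this vector lie in $[0,pn)$, and $n<p$. The statements about cohomology follow from Propositions \ref{fill} and \ref{top}, with $L_p=L(\Omega)$.
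\end{proof}

\section{Dependence on $p$}

\begin{proof}[Proof of Theorem \ref{primes}]
Write $q=\sum_{j=0}^t\epsilon_j2^j$ in binary. Form a $2$-complex with one vertex and loops $g_0,\dots,g_t$. Attach $2$-cells along $g_j^2g_{j+1}^{-1}$ for $j<t$, and along $\prod_jg_j^{\epsilon_j}$. Its cellular boundary matrix is square with cokernel $\Z/q$. So its second cohomology with coefficients in $k$ is $k/qk$.

The attaching words have total length $O(t)$. A bounded number of barycentric subdivisions therefore gives a clique complex with $O(t)$ vertices. Apply Theorem \ref{main}.
\end{proof}

Taking $q$ prime, we see that the exceptional primes for $GL_N$ reach $\exp(cN^{1/4})$ for some $c>0$ and infinitely many $N$.

\section{The complexity of the vanishing problem}

Homology of clique complexes is known to be hard to compute \cite{AdS,CK}, and over the rationals it is PSPACE-complete \cite{Ru}. We need a version for the top degree and an arbitrary field, so we include a proof. The use of joins to represent tensor products follows \cite{CK}.

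\begin{prop}\label{hard}
Fix a language in PSPACE. From an input one can construct in polynomial time a clique complex $K$, together with its dimension, such that over every field $\widetilde H^{\dim K}(K)=0$ if and only if the input lies in the language.
\end{prop}

\begin{proof}
\emph{A machine.} Encode the states $y$ of a deterministic polynomial space computation by $b$ bits. Let $y_0$ be the initial state, and let rejecting states repeat forever. Define a process on pairs $(y,t)$ with $0\le t<2^b$. It stops if $y$ is accepting. Otherwise it passes to $(y_0,0)$ if $t=2^b-1$, and to $(\operatorname{next}(y),t+1)$ if not. Every orbit stops or reaches $(y_0,0)$. So all orbits stop if and only if the input is accepted.

One step of the process is computed by a circuit of polynomial size. Take a Turing machine on $n\ge2$ cells which evaluates this circuit repeatedly, keeping its place in the evaluation in its internal state. It has polynomially many states and cells. We let its rules depend on the position of the head, and we arrange that it moves or halts at every step. From any configuration it halts or reaches the start of an evaluation. So it halts from every configuration if and only if the input is accepted.

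\emph{Linear equations.} Write configurations as words in $Q^n$. Here $Q$ consists of head symbols, which record a state and a tape symbol, and of tape symbols marked by an arrow pointing towards the head. Consider the functions $F:Q^n\to k$ with these two properties:
\begin{itemize}
\item $F$ vanishes on non-configurations and on halting configurations;
\item $F$ takes equal values on successive configurations.
\end{itemize}
A non-zero $F$ exists if and only if some run is infinite.

View $F$ as an element of $(k^Q)^{\otimes n}$, and let $\delta_a$ be evaluation at $a\in Q$. The first property is a list of equations $(\delta_a\otimes\delta_b)F=0$, each applied to two adjacent tensor factors. A move rewrites two adjacent symbols $ab$ as $a'b'$. The mixed pairs $ab'$ and $a'b$ contain two heads or two opposite arrows, so they occur in no configuration. Moreover, the rewritten word is a configuration if and only if the original word is. Given the first property, the second is therefore a list of equations
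\[
\bigl((\delta_a+\delta_{a'})\otimes(\delta_b-\delta_{b'})\bigr)F=0 .
\]
Thus all our equations have the form $(\phi\otimes\phi')F=0$ on adjacent factors, where $\phi,\phi'$ belong to $\mathcal F=\{\delta_a\}\cup\{\delta_a\pm\delta_{a'}\mid a\ne a'\}$.

\emph{A complex.} Form a $2$-complex $X$ with one vertex and a loop $g_\phi$ for each $\phi\in\mathcal F$. For $a\in Q$ attach a cell $e_a$ along $\prod_\phi g_\phi^{\phi_a}$, where $\phi_a$ is the coefficient of $\delta_a$ in $\phi$. For $\phi\in\mathcal F$ attach a cell $e_\phi$ along $g_\phi^{-1}$. The $2$-cycles of $X$ are the chains
\[
\sum_aF(a)e_a+\sum_\phi\phi(F)e_\phi\qquad(F\in k^Q).
\]
Subdivide $X$ to a clique complex of polynomial size, and choose a vertex $v_\phi$ in the interior of each $e_\phi$.

The join of $n$ copies of $X$ is a clique complex of dimension $3n-1$, and its top cycles form the space $(k^Q)^{\otimes n}$. Delete the edge between $v_\phi$ in one copy and $v_{\phi'}$ in the next, together with all faces containing it. This imposes exactly the equation $(\phi\otimes\phi')F=0$ on the top cycles.

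Do this for all our equations, and call the result $K$. It is a clique complex. Its dimension is still $3n-1$, because joins of triangles from the cells $e_a$ are untouched. Its top cohomology is dual to the space of solutions $F$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{pspace}]
For hardness, combine Proposition \ref{hard} with Theorem \ref{main}. Choose a prime $N<p\le2N$ and take $i=e+\dim K$.

It remains to decide vanishing in polynomial space. Twist by a power of the determinant so that all entries of $\lambda$ are at least $N$. By strong linkage the $H^j(\lambda)$ are then polynomial modules of degree $|\lambda|$. Let $A$ be the Schur algebra of this degree. Extensions between $A$-modules agree with those over $GL_N$ \cite[Chapter A]{J}. Hence, as vector spaces,
\[
H^i(\lambda)\simeq\Ext^i_{GL_N}(A,\cH(\lambda+\rho))\simeq H^i(B,A^*\otimes\lambda).
\]
Let $U$ be the unipotent radical of $B$. The last group is computed by the weight zero part of the Hochschild complex $k[U]^{\otimes\bullet}\otimes A^*\otimes\lambda$, which is defined over $\mathbb F_p$.

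Here $A^*$ is the space of forms of degree $|\lambda|$ in the matrix entries, and each coordinate on $U$ has a weight of positive height. So the terms in degrees $\le i+1$ have bases of monomials of polynomially bounded degree in polynomially many variables. An entry of a differential is a coefficient in an explicit product of polynomials. It can be computed in polynomial space by running through the terms of the product.

The rank of a matrix over $\mathbb F_p$ can be computed in space polynomial in $\log p$ and the logarithm of its size, by Mulmuley's parallel algorithm \cite{M}. Recomputing matrix entries when they are needed, we obtain $\dim H^i(\lambda)$ in polynomial space.
\end{proof}

\section{Other types and the remaining cases}

Let $G'$ be a simply connected semisimple group with a standard Levi subgroup whose derived group is $SL_N$. Extend $\lambda_p$ to a weight $\lambda'$ which is sufficiently positive on the remaining simple coroots. In the proof of Proposition \ref{fill} we saw that every $H^i(\lambda_p)$ is a direct sum of copies of the one dual Weyl module $L(\Omega)$. By Kempf's theorem and induction in stages, $H^i(\lambda')$ is then a direct sum of equally many copies of one dual Weyl module for $G'$. So \eqref{eq:main} holds for $G'$ with this module in place of $L_p$. In particular, the vanishing problem is PSPACE-hard in each of the classical series.

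Three questions are not settled here. Our weights lie on walls, and we have not proved the same results in the interior of alcoves. We have not treated quantum groups at complex roots of unity. Finally, the construction needs a number of residues modulo $p$ that grows with the graph, and we do not know the complexity of the vanishing problem for a fixed prime.

\end{document}
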